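\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ox}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Cocycle twists of $q$-deformed compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
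We classify the unitary $2$-cocycles on $L^\infty(\SU_q(2))$ in terms of weighted graphs with a tail. Different classes twist $\SU_q(2)$ into non-isomorphic locally compact quantum groups. For $q$ close to $1$ only the three known ones appear, while there is a continuum as soon as $q^{-2}$ exceeds the golden ratio. For a general compact simple Lie group, we show that every cocycle determines a real form of the Lie algebra or a contraction of one, and that no noncompact real form other than $\fr{so}(2n,1)$ can occur. In particular, $\fr{su}(1,1)$ is the only Hermitian real form that can be reached by twisting.
\end{abstract}

\maketitle

\section{Introduction}

The operator algebraic quantization of noncompact real simple Lie groups has been a difficult problem since Woronowicz showed that $\SU_q(1,1)$ does not exist on the C$^*$-level \cite{Wor91}. A substitute $\widetilde{\SU}_q(1,1)$, which is a locally compact quantum group in the sense of \cite{KV00}, was constructed by Koelink and Kustermans \cite{KK03}. De Commer then found a conceptual source for it. He proved that twisting the coproduct by a unitary $2$-cocycle always gives a locally compact quantum group \cite{DC11a}, and that both $\widetilde{\mathrm E}_q(2)$ and $\widetilde{\SU}_q(1,1)$ are twists of $\SU_q(2)$ \cite{DC12a,DC11c}. In \cite{DC11c} he proposed this as a route to higher dimensional groups, while warning that the phenomenon might be isolated.

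Evidence in favor of this route was given by Elzinga and Yamashita \cite[Section 4.3]{EY22}. For a simple real Lie algebra $\fr k\oplus\fr p$ of Hermitian type, they showed that its formal quantized function algebra is related by $2$-cocycles to those of the compact form $\fr k\oplus i\fr p$ and of the semidirect product $\fr p\rtimes\fr k$. This leads to two questions. Which quantum groups are twists of $\SU_q(2)$? And in higher rank, which real forms can be reached by actual unitary cocycles?

Our first main result (Theorem \ref{thm:class}) answers the first question completely. The cohomology classes of cocycles on $\SU_q(2)$, and also the isomorphism classes of the twisted quantum groups, correspond to the weighted graphs of De Commer and Yamashita \cite{DCY15} whose random walk almost surely escapes along a single half-line. The known twists come from the graphs $A_\infty$, $A_{\infty,\infty}$ and $D_\infty$. They exhaust the list exactly when $q^{-2}$ is at most the real root $1.3247\ldots$ of $x^3=x+1$. The list is finite when $q^{-2}$ is less than the golden ratio, and has the cardinality of the continuum when $q^{-2}$ is larger (Theorem \ref{thm:count}). Thus we obtain uncountably many new locally compact quantum groups.

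In higher rank we find an obstruction instead. Let $G$ be a simply connected compact simple Lie group. We show that the projective representations of $G_q$ can always be differentiated. This attaches to each cocycle a labeling $\eps$ of the Dynkin diagram by $0,\pm1$, hence a real Lie algebra $\fr g_\eps$, which is the infinitesimal type of the twist in the sense of \cite{DC11c,DC13}. Our second main result (Theorem \ref{thm:obstruction}) implies that if $\fr g_\eps$ is a noncompact real form, then it is $\fr{so}(2n,1)$. So the formal twist from the compact form to a Hermitian form has a unitary counterpart only for $\fr{su}(1,1)$. No regularity is assumed on the cocycle. The theorem concerns twists of $G_q$, and does not rule out other constructions; for split groups in a different regime of the parameter, see \cite{DCJM26} and the references there.

Our proofs borrow several ideas. Lemmas \ref{lem:S}--\ref{lem:center} adapt to module categories the Poisson integral of Izumi \cite{Izu02}; compare \cite{NY17}. The two thresholds for $q^{-2}$ are familiar from the study of graph norms \cite{Hof72,MS05}. Lemma \ref{lem:podles} uses the Podle\'s spheres \cite{Pod87}, their invariant integrals \cite{NM90}, and the mechanism behind their Morita equivalences \cite{DC12b}.

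Section \ref{sec:prelim} recalls what we need about cocycles and ergodic actions. Section \ref{sec:su2} treats $\SU_q(2)$, and Section \ref{sec:real}, which is largely independent of it, treats general $G$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

We fix $0<q<1$. Hilbert spaces are separable, and inner products are linear in the second variable. Let $G$ be a simply connected compact semisimple Lie group, with maximal torus $T$, complexified Lie algebra $\fr g$, simple roots $\alpha_i$, and half sum of positive roots $\rho$. Put $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. The generators $E_i,F_i,K_\omega$ of $U_q(\fr g)$, with $K_i=K_{\alpha_i}$, satisfy
\begin{gather*}
K_\omega E_i=q^{(\omega,\alpha_i)}E_iK_\omega,\qquad [E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\\
E_i^*=F_iK_i,\qquad \hat\Delta(E_i)=E_i\ox1+K_i\ox E_i .
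\end{gather*}
We write $\Delta$ and $h$ for the coproduct and the Haar state of $L^\infty(G_q)$. For $G=\SU(2)$ we drop the index $i$, take $q_i=q$, identify weights with integers, and denote by $V_l$ the irreducible representation of dimension $l+1$. We put $[n]=(q^{-n}-q^n)/(q^{-1}-q)$.

Let $\beta\colon N\to N\ox L^\infty(G_q)$ be an action on a von Neumann algebra, and $\E=(\id\ox h)\beta$ the conditional expectation onto the fixed points. An element is \emph{regular} if it lies in a finite sum of isotypic components. The regular elements form a $U_q(\fr g)$-module $*$-algebra under $u\rhd x=(\id\ox u)\beta(x)$. In particular,
\[
E_i\rhd(xy)=(E_i\rhd x)y+(K_i\rhd x)(E_i\rhd y),\qquad F_i\rhd x=-(E_i\rhd x^*)^* .
\]
Let $\vph$ be a faithful invariant normal state, and $\|x\|_2=\vph(x^*x)^{1/2}$. Then $\rhd$ is a $*$-representation for this Hilbert norm, and the isotypic components of any $x\in N$ sum to $x$ in it. The modular operator of $\vph$ implements the square $\Ad K_{2\rho}^{-1}$ of the antipode on $U_q(\fr g)$, so the automorphisms
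\begin{equation}\label{eq:theta}
\theta_t(x)=\sigma^\vph_t(K_{2\rho}^{it}\rhd x)
\end{equation}
commute with $\beta$. If $\beta$ is ergodic, the isotypic components are finite dimensional \cite{Boc95}, and $\vph$ is the only unital invariant functional on the regular elements.

\subsection{Cocycles and Projective Representations}\label{sec:cocycles}

A \emph{cocycle} on $G_q$ is a unitary $\Omega\in L^\infty(G_q)\ox L^\infty(G_q)$ such that
\[
(\Omega\ox1)(\Delta\ox\id)(\Omega)=(1\ox\Omega)(\id\ox\Delta)(\Omega).
\]
Let $H^2(G_q)$ be the set of cocycles modulo $\Omega\sim(v\ox v)\Omega\Delta(v)^*$ for unitary $v$. The \emph{twist} $(L^\infty(G_q),\Delta_\Omega)$, with $\Delta_\Omega=\Omega\Delta(\cdot)\Omega^*$, is a locally compact quantum group \cite{DC11a}. Note that these are not the dual cocycles, which describe fiber functors on the representation category of $G_q$.

An \emph{$\Omega$-representation} is a unitary $W\in B(H)\ox L^\infty(G_q)$ with $(\id\ox\Delta)(W)=W_{12}W_{13}\Omega_{23}$. It defines an action $x\mapsto W(x\ox1)W^*$ on $B(H)$, and is irreducible when this action is ergodic. We use the following facts.
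\begin{itemize}
\item Every cocycle has an irreducible $\Omega$-representation \cite{DC11b}. If the twist is compact, there is a finite dimensional one \cite[Section 4]{DC11b}.
\item Every action on $B(H)$ comes from an $\Omega$-representation for some $\Omega$ \cite{DCMN21}.
\end{itemize}
The action determines $W$ up to a right factor $1\ox v$, so it determines the class of $\Omega$. Actions on $B(H_1)$ and $B(H_2)$ give the same class exactly when they are the diagonal corners of an action on $B(H_1\oplus H_2)$. Hence \emph{$H^2(G_q)$ is the set of equivariant Morita equivalence classes of ergodic actions on type I factors.}

\subsection{Ergodic Actions and Weighted Graphs}\label{sec:graphs}

Let $\SU_q(2)$ act ergodically on $N$. For a finite dimensional unitary representation $U$ on $V$, we let it act on $B(V)\ox N$ by $y\mapsto U_{13}(\id\ox\beta)(y)U_{13}^*$. The pairs $X=(V,p)$, with $p\in B(V)\ox N$ an invariant projection, form a semisimple module category whose morphisms are the invariant elements. Put $N_X=p(B(V)\ox N)p$, so that $N_{V'\ox X}=B(V')\ox N_X$ and $\End(X)$ is the fixed point algebra of $N_X$. For a simple object $a$, let $\vph_a$ be the invariant state of $N_a$. Then
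\[
\omega_l=[l+1]^{-1}\Tr(K^{-1}\,\cdot\,)\ox\vph_a
\]
is an invariant state on $N_{V_l\ox a}$, and Schur's lemma gives
\begin{equation}\label{eq:slice}
(\id\ox\vph_a)(S)=\omega_l(S)1\qquad(S\in\End(V_l\ox a)).
\end{equation}

The graph $\Gamma$ of $N$ has the classes of simple objects as vertices. It has one edge $e$ from $a$ to $b$ for each eigenvalue, with multiplicity, of the density matrix of $\omega_1$ on the block $B(\Hom(b,V_1\ox a))$ of $\End(V_1\ox a)$. We write this eigenvalue as $w(e)/[2]$. The weighted graph is connected and \emph{fair and balanced}: the weights of the edges leaving any vertex sum to $[2]$, and there is a fixed point free involution $e\mapsto\bar e$ reversing the edges, with $w(e)w(\bar e)=1$. By \cite[Theorem 2.4]{DCY15}, this gives a bijection from the equivariant Morita equivalence classes of ergodic actions to the isomorphism classes of connected fair and balanced graphs.

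Every weight is at least $1/[2]$, so the valence of a vertex (the number of edges leaving it) is at most $[2]^2$. Let $P_l(a,b)$ be the value of $\omega_l$ on the $b$-isotypic projection of $V_l\ox a$. The matrices $P_l$ are stochastic, and the $[l+1]P_l$ satisfy the fusion rules of the $V_l$. By \emph{the random walk} on $\Gamma$ we mean the one given by $P_1$, which follows $e$ with probability $w(e)/[2]$.

\section{Cocycles from Graphs with a Tail}\label{sec:su2}

\subsection{The Classification}

A \emph{tail} of $\Gamma$ is a sequence of distinct vertices $t_0,t_1,\dots$ such that, for $R\ge1$, exactly two edges leave $t_R$, going to $t_{R-1}$ and $t_{R+1}$. We call a connected fair and balanced graph \emph{escaping} if it has a tail along which the random walk almost surely tends to infinity. By connectedness, this does not depend on the starting point.

\begin{thm}\label{thm:class}
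The von Neumann algebra of an ergodic action of $\SU_q(2)$ is a type I factor if and only if its graph is escaping. Hence $H^2(\SU_q(2))$ is in bijection with the set of isomorphism classes of escaping graphs. Moreover, different classes give non-isomorphic twists.
\end{thm}

We begin with an observation on tails. Let $D_R$ be the product of the weights along a tail from $t_0$ to $t_R$. Fairness gives $D_{R+1}+D_{R-1}=[2]D_R$, so
\begin{equation}\label{eq:D}
D_R=Aq^{-R}+Bq^R,\qquad A\ge0,\quad A+B=1.
\end{equation}
Here $A>0$ is equivalent to $D_1>q$. An outward step from $t_R$ has probability $D_{R+1}/([2]D_R)$. If $A=0$ this is $q/[2]<1/2$, and the walk almost surely does not escape along the tail. If $A>0$ it tends to $q^{-1}/[2]>1/2$, and the probability of escaping along the tail from $t_R$ tends to $1$ as $R\to\infty$.

Next we approximate elements of $N$ by morphisms. Let $\eta_0,\dots,\eta_l$ be the orthonormal basis of $V_l$ with $K\eta_n=q^{l-2n}\eta_n$ and $E\eta_n=b_{l,n}\eta_{n-1}$, where $b_{l,0}=0$ and $b_{l,n}>0$ for $1\le n\le l$. We have
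\[
b_{l,n+1}^2-q^{-2}b_{l,n}^2=\frac{1-q^{2(l-2n)}}{q^{-1}-q},
\]
so $b_{l,n}$ has a positive limit as $l\to\infty$ for each fixed $n\ge1$. Matrix entries refer to these bases.

\begin{lem}\label{lem:S}
Let $\SU_q(2)$ act on a von Neumann algebra $N$, and let $x$ be regular of weight $k$. For large $l$ there is a unique invariant element $S_l(x)\in B(V_l,V_{l-k})\ox N$ with $S_l(x)_{00}=x$. It satisfies $S_l(x)^*=S_{l-k}(x^*)$ and, for each $n$,
\[
\lim_{l\to\infty}\|S_l(x)(\eta_n\ox1)-\eta_n\ox x\|=0 .
\]
\end{lem}

\begin{proof}
Invariant elements $S$ have regular entries, and correspond to the $U_q(\fr{sl}_2)$-linear maps $\eta\mapsto S(\eta\ox1)$. Thus they correspond to the vectors $\zeta=\sum_n\eta_n\ox x_n$ of weight $l$, with $x_n$ regular, that are killed by $E\ox1+K\ox E$. This forces
\[
x_{n+1}=-q^{l-k-2n}\,b_{l-k,n+1}^{-1}\,E\rhd x_n .
\]
Since a power of $E$ kills $x$, for large $l$ there is a unique solution with $x_0=x$, and $\zeta=\eta_0\ox x+O(q^l)$. Uniqueness gives the formula for the adjoint. Finally,
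\[
S_l(x)(\eta_n\ox1)=(b_{l,1}\cdots b_{l,n})^{-1}(E^*\ox1+K\ox E^*)^n\zeta ,
\]
and all terms containing $K\ox E^*$ are $O(q^l)$.
\end{proof}

From now on the action on $N$ is ergodic. For a vertex $a$, consider the unital completely positive maps
\[
\tau_l\colon N_a^T\to\End(V_l\ox a),\qquad \tau_l(x)=\E(1\ox x).
\]
They satisfy $\omega_l\tau_l=\vph_a$, so they are contractive for the $2$-norms.

\begin{lem}\label{lem:tau}
We have $\|\tau_l(x)\|_2\to\|x\|_2$ for all $x\in N_a^T$.
\end{lem}

\begin{proof}
We may assume that $x$ is regular. Put $S=S_l(x)$. By \eqref{eq:slice}, $\|S\|_2^2=\vph_a((S^*S)_{nn})$ for every $n$. Hence $\|S_{nn}\|_2\le\|S\|_2$, and $\|S\|_2\to\|x\|_2$ by Lemma \ref{lem:S}. The same lemma and dominated convergence give
\[
\omega_l(\tau_l(x)^*S)=\omega_l((1\ox x^*)S)=\sum_{n=0}^l\frac{q^{2n-l}}{[l+1]}\,\vph_a(x^*S_{nn})\to\|x\|_2^2 .
\]
The claim follows from the Cauchy--Schwarz inequality.
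\end{proof}

\begin{lem}\label{lem:center}
If $N$ is a factor, then all bounded harmonic functions on $\Gamma$ are constant. If all bounded harmonic functions are constant, then $Z(N)^T=\C$.
\end{lem}

\begin{proof}
For a function $f$ on the vertices, let $f_X\in\End(X)$ be equal to $f(b)$ on the $b$-isotypic part of $X$. These are exactly the families of endomorphisms that commute with all morphisms.

Suppose that $N$ is a factor and $f$ is bounded and harmonic. The fusion rules give $P_lf=f$ for all $l$. Take $X=a\oplus b$ and put $z_l=(f_{V_l\ox X})_{00}\in N_X$. For $x\in N_X$ regular of weight $k$, we have $f_{V_{l-k}\ox X}S_l(x)=S_l(x)f_{V_l\ox X}$. Taking the $(0,0)$ entry, and applying Lemma \ref{lem:S} to $x$ and $x^*$, we get $\|z_{l-k}x-xz_l\|\to0$. So a weak cluster point of the Ces\`aro means of $(z_l)$ is central in the factor $N_X$, hence scalar. Evaluating $\vph_a$ on the $a$-corner of $z_l$ gives $(P_lf)(a)=f(a)$, and likewise for $b$. Thus $f(a)=f(b)$.

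For the second claim take $z\in Z(N)^T$, and put $z_X=p(1\ox z)$ for $X=(V,p)$. The family $\E(z_X)$ commutes with all morphisms, so it equals $f_X$ for the bounded function $f(b)=\vph_b(z_b)$. In particular $\tau_l(z_a)=f_{V_l\ox a}$. Applying $\omega_1$ shows that $f$ is harmonic, hence constant. Lemma \ref{lem:tau} now gives $\|z_a\|_2=|\vph_a(z_a)|$ for all $a$, so $z$ is scalar.
\end{proof}

\begin{lem}\label{lem:atomic}
If $\Gamma$ is escaping along $(t_R)$, then $N_{t_0}^T$ is a product of matrix algebras.
\end{lem}

\begin{proof}
Let $u_l(R)$ stand for either $\dim\Hom(t_R,V_l\ox t_0)$ or $[l+1]P_l(t_0,t_R)/D_R$, and put $u_{-1}=0$. In both cases the fusion rules give
\[
u_{l+1}(R)+u_{l-1}(R)=u_l(R+1)+u_l(R-1)\qquad(l\ge0,\ R\ge1).
\]
So $u_{l+1}(R+1)-u_l(R)$ is unchanged under $(l,R)\mapsto(l-1,R+1)$, and it vanishes for $l=-1$. Hence $u_l(R)$ depends only on $l-R$, and is zero for $R>l$. We may therefore write
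\[
\dim\Hom(t_{l-n},V_l\ox t_0)=m_n,\qquad P_l(t_0,t_{l-n})=\frac{\mu_nD_{l-n}}{[l+1]}\qquad(0\le n\le l).
\]
By \eqref{eq:D}, the last expression is at most a constant times $\mu_nq^n$, and tends to $\pi_n=A(1-q^2)\mu_nq^n$. Fatou's lemma gives $\sum_n\pi_n\le1$. As $A>0$, dominated convergence shows that the mass of the tail under $P_l(t_0,\cdot)$ tends to $\sum_n\pi_n$.

Now $P_1^k$ is a convex combination of the $P_l$, in which the coefficient of $P_l$ is at most $[l+1](2/[2])^k$. This tends to $0$ as $k\to\infty$. So the probability that the walk is in the tail at time $k$ also tends to $\sum_n\pi_n$, and therefore $\sum_n\pi_n=1$.

Let $Q_{l,n}\in\End(V_l\ox t_0)$ be the central projection corresponding to $t_{l-n},\dots,t_l$. Taking limits along a free ultrafilter, define
\[
\psi_n(x)=\lim_l\omega_l(Q_{l,n}\tau_l(x))\qquad(x\in N_{t_0}^T).
\]
Then $0\le\psi_n\le\vph_{t_0}$ and $\psi_n(1)=\pi_0+\dots+\pi_n$. Hence the $\psi_n$ are normal and converge to $\vph_{t_0}$ in norm. By Lemma \ref{lem:tau}, the value of $\omega_l$ on the positive element $\tau_l(x^*x)-\tau_l(x)^*\tau_l(x)$ tends to $0$. Thus
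\[
\psi_n(x^*x)=\lim_l\|Q_{l,n}\tau_l(x)\|_2^2
\]
is a limit of positive forms of rank at most $m_0^2+\dots+m_n^2$. So the GNS representations of the $\psi_n$ are a faithful family of finite dimensional normal representations.
\end{proof}

\begin{lem}\label{lem:tail}
If $N$ is a type I factor, then $\Gamma$ is escaping.
\end{lem}

\begin{proof}
Each $N_a$ is a type I factor. Let $\varrho_a$ be the density matrix of $\vph_a$. Decompose $V_1\ox a$ by minimal projections that diagonalize $\omega_1$ on $\End(V_1\ox a)$. Since $\omega_1=\omega_1\E$, we obtain a unitary equivalence
\[
K^{-1}\ox\varrho_a\cong\bigoplus_{e\colon a\to b}w(e)\varrho_b .
\]
Comparing norms, some edge $e\colon a\to b$ satisfies $w(e)\|\varrho_b\|=q^{-1}\|\varrho_a\|$. Choose an infinite path $a_0,a_1,\dots$ along such edges $e_1,e_2,\dots$. It does not backtrack, because $e$ and $\bar e$ cannot both satisfy this equation. As $\|\varrho_{a_k}\|\le1$, the products $D_k=w(e_1)\cdots w(e_k)$ satisfy
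\begin{equation}\label{eq:growth}
q^kD_k\ge\|\varrho_{a_0}\| .
\end{equation}

Let $o_k$ be the total weight of the edges leaving $a_k$ other than $\bar e_k$ and $e_{k+1}$. It is either $0$ or at least $1/[2]$. Fairness reads $D_{k+1}+D_{k-1}+o_kD_k=[2]D_k$, which means that $y_k=q^k(D_{k+1}-qD_k)$ satisfies $y_k=y_{k-1}-o_kq^kD_k$. If infinitely many $o_k$ were nonzero, then $y_k$ would eventually be negative by \eqref{eq:growth}. This would give $D_{k+1}<qD_k$, contradicting \eqref{eq:growth}. So $a_k$ has valence two for large $k$, and then \eqref{eq:growth} forces $w(e_k)\to q^{-1}$.

If this final part of the path repeats a vertex, then $\Gamma$ is a cycle of some length $n\ge1$, with weight $q^{-1}$ in one direction. This is the graph of $L^\infty(\Z_n\backslash\SU_q(2))$. That algebra is not a factor: it contains the $n$-th power of the phase of the off-diagonal generator, which is central in $L^\infty(\SU_q(2))$. Hence the final part of the path is a tail with $A>0$. The probability of escaping along it is a bounded harmonic function that tends to $1$ along the tail. By Lemma \ref{lem:center} it is identically $1$.
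\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Suppose that $\Gamma$ is escaping. By Morita invariance we may take $N=N_{t_0}$. If $f$ is bounded and harmonic, the martingale convergence theorem shows that $\lim_Rf(t_R)$ exists and equals $f(a)$ for every $a$. So $Z(N)^T=\C$ by Lemma \ref{lem:center}.

By Lemma \ref{lem:atomic}, $N^T$ has a minimal projection $p$. The circle $T$ acts ergodically on $pNp$, which is therefore commutative. The central support of $p$ is $T$-invariant, hence equal to $1$. Thus $N$ is of type I.

Suppose $Z(N)\ne\C$. Since $T$ acts ergodically on the center, it contains a unitary $u$ of some weight $k>0$. For each minimal projection $p'\in N^T$, a nonzero weight vector in $p'Np$ is a multiple of a partial isometry from $p$ to $p'$. Multiplying by a power of $u$, we can arrange its weight to be in $\{0,\dots,k-1\}$. Two projections with the same weight are equivalent in $N^T$. So $N^T$ has at most $k$ blocks, and is finite dimensional. However, the elements $u^{2n}$ show that $N$ contains $V_l$ for infinitely many even $l$, and each of these has a vector of weight zero. This contradiction shows that $N$ is a factor. Together with Lemma \ref{lem:tail} and Sections \ref{sec:cocycles} and \ref{sec:graphs}, this proves the first two claims.

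For the last one, let $\vartheta$ be an automorphism of $L^\infty(\SU_q(2))$ with $(\vartheta\ox\vartheta)\Delta_\Omega=\Delta_{\Omega'}\vartheta$. Then $\Omega''=(\vartheta\ox\vartheta)(\Omega)^*\Omega'$ is a cocycle with $\Delta_{\Omega''}\vartheta=(\vartheta\ox\vartheta)\Delta$. Its twist is compact, so it has a finite dimensional irreducible representation. Every finite dimensional ergodic action of $\SU_q(2)$ is Morita equivalent to the trivial one \cite{Voi11}. Hence $\Omega''=(v\ox v)\Delta(v)^*$ for a unitary $v$. Then $\vartheta'=\Ad(v^*)\vartheta$ is an automorphism of the quantum group $\SU_q(2)$, and $\Omega'\sim(\vartheta'\ox\vartheta')(\Omega)$. Such an automorphism fixes the class of $V_1$ and the invariant state on $B(V_1)$, so it does not change the weighted graph of any action. Therefore $\Omega'\sim\Omega$.
\end{proof}

\subsection{Counting the Twists}

Let $\lambda_0$ be the real root of $x^3=x+1$, and $\lambda_1=(1+\sqrt5)/2$.

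\begin{thm}\label{thm:count}
The set $H^2(\SU_q(2))$
\begin{enumerate}
\item has exactly three elements if $q^{-2}\le\lambda_0$;
\item is finite with more than three elements if $\lambda_0<q^{-2}<\lambda_1$;
\item is countably infinite if $q^{-2}=\lambda_1$;
\item has the cardinality of the continuum if $q^{-2}>\lambda_1$.
\end{enumerate}
\end{thm}

\begin{proof}
We count escaping graphs. If all vertices have valence two, the graph is the line $A_{\infty,\infty}$, and \eqref{eq:D} holds on $\Z$ with $A,B\ge0$. It is escaping exactly when $AB=0$, which gives one isomorphism class. Otherwise we prolong the tail backwards until the valence of $t_0$ is not two. The condition $A>0$ then says:
\begin{equation}\label{eq:rest}
\text{the edges leaving $t_0$, other than the one to $t_1$, have total weight less than $q^{-1}$.}
\end{equation}
For a finite tree with a tail attached, fairness determines the weights, starting from the leaves. If the weights on the finite part are positive and satisfy \eqref{eq:rest}, they extend to the tail by \eqref{eq:D} and the graph is escaping.

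Put $w_k=[k]/[k+1]$. Then $w_{k+1}=1/([2]-w_k)$ and $w_k$ increases to $q$. By induction, the first edge of any non-backtracking path of length $k$ has weight at least $w_k$. Direct computation gives
\[
w_1+w_2<q^{-1}\iff q^{-2}>\lambda_0,\qquad 3w_1<q^{-1}\iff q^{-2}>2,
\]
and shows that $q^{-1}-w_1-q$ has the same sign as $q^{-2}-\lambda_1$.

Let $Y_k$ be a tail with two paths of lengths $1$ and $k$ attached at $t_0$. It is escaping exactly when $w_1+w_k<q^{-1}$. So the half-line $A_\infty$ and $Y_1=D_\infty$ always occur, $Y_2$ occurs for $q^{-2}>\lambda_0$, and all $Y_k$ occur for $q^{-2}\ge\lambda_1$.

Now let $q^{-2}\le\lambda_1$, and take an escaping graph other than $A_\infty$ and $A_{\infty,\infty}$. By \eqref{eq:rest}, $t_0$ has valence three. Let $e,e'$ be its two edges outside the tail. Unless both end in leaves, we get $w_1+w_2<q^{-1}$. This proves (1). In general $w(e),w(e')<q^{-1}-w_1\le q$, so the non-backtracking paths starting with $e$ or $e'$ have bounded length. Hence the complement of the tail is a finite tree. If $q^{-2}<\lambda_1$, then $q^{-1}-w_1<q$, and both its depth and its valences are bounded in terms of $q$. This proves (2) and (3).

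For (4), choose $s\in(q,1)$ with $s^{-2}>\lambda_1$, that is, $s^{-2}-s^2>1$. Put $\sigma=s+s^{-1}<[2]$. Given an infinite set $\Sigma$ of negative integers, let $\Gamma$ be the line $\Z$ with a leaf attached at each $m\in\Sigma$. Put $f(n)=\sum_{m\in\Sigma}s^{|n-m|}$ on $\Z$, and give $f$ the value $f(m)/\sigma$ on the leaf at $m$. Writing $\Gamma$ also for the adjacency matrix, we have $\Gamma f=\sigma f$ outside $\Sigma$, and
\[
(\Gamma f)(m)=\sigma f(m)+\sigma^{-1}\bigl(f(m)-s^{-2}+s^2\bigr)\qquad(m\in\Sigma).
\]
So $\Gamma f\le\sigma f$ if all gaps of $\Sigma$ are large enough. Then there are at most $\sigma^nf(a)/f(b)$ paths of length $n$ from $a$ to $b$.

Let $F(a,b)<\infty$ be the sum of $[2]^{-\text{length}}$ over the paths from $a$ to $b$ that visit $b$ only at the end. The ratio $d(a)=F(a,R)/F(0,R)$ is independent of the large integer $R$, and satisfies $\Gamma d=[2]d$. So $w(a\to b)=d(b)/d(a)$ is fair and balanced. A path of length $n$ from $a$ to $b$ has probability $[2]^{-n}d(b)/d(a)$. Hence the walk is transient, and from $0$ it reaches each $R>0$ with probability $F(0,R)d(R)=1$. It therefore escapes along the positive half-line. The sequence of gaps of $\Sigma$ is an invariant of $\Gamma$, so we get continuum many classes. There cannot be more, as the graphs are countable.
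\end{proof}

\subsection{Example: the First New Twist}

The graphs $A_\infty$, $A_{\infty,\infty}$ and $D_\infty$ belong to the point, the standard Podle\'s sphere and the quantum projective plane \cite{DCY15}. Their twists are $\SU_q(2)$, $\widetilde{\mathrm E}_q(2)$ and $\widetilde{\SU}_q(1,1)$ \cite{DC12a,DC11c}. As $q$ decreases, the next graph to appear is $Y_2$, for $q<\lambda_0^{-1/2}=0.868\ldots$. The multiplicities $m_l$ of $V_l$ in the type I factor $N_{t_0}$ at its branch point are given by
\[
\sum_lm_lx^l=\bigl((1-x\Gamma+x^2)^{-1}\bigr)_{t_0t_0}=\frac{(1+x^2)(1+x^2+x^4)}{1-x^4-x^6}.
\]
They grow exponentially, so this action does not deform any classical homogeneous space.

\section{Real Forms from Cocycles}\label{sec:real}

\subsection{Differentiating Projective Representations}

Let $G$ be general again. Take an action $\beta$ of $G_q$ on $B(H)$ and a faithful invariant normal state $\vph=\Tr(\varrho\,\cdot\,)$. Projective representations of a torus lift, so the action of $T$ is implemented by a unitary representation, unique up to a character. It commutes with $\varrho$, and defines positive operators $K_\omega$ on $H$.

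We grade $H$ by the weight and the eigenvalue of $\varrho K_{2\rho}$. The grading group is $\hat T\times\R_{>0}$, written additively, and we regard roots as elements of the first factor. The graded pieces $H_\mu$ are finite dimensional, and their algebraic sum $H^\circ$ is the span of the eigenvectors of $\varrho$. Give $\cE_\gamma=\prod_\mu B(H_\mu,H_{\mu+\gamma})$ the product topology, and let $\cE=\bigoplus_\gamma\cE_\gamma$. This is a $*$-algebra of operators on $H^\circ$, and only scalars commute with it.

Let $\cA_\gamma\subset\cE_\gamma$ be the space of regular elements of degree $\gamma$, and $\cA=\bigoplus_\gamma\cA_\gamma$. By \eqref{eq:theta}, the isotypic projections preserve degrees, and $E_i\rhd\cA_\gamma\subset\cA_{\gamma+\alpha_i}$. In particular $\cA_\gamma$ is dense in $\cE_\gamma$, and $\cA$ is weakly dense in $B(H)$.

\begin{prop}\label{prop:X}
There are unique $X_i\in\cE_{\alpha_i}$ such that
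\begin{equation}\label{eq:inner}
E_i\rhd x=X_ix-K_ixK_i^{-1}X_i,\qquad F_i\rhd x=X_i^*K_i^{-1}xK_i-xX_i^*\qquad(x\in\cA).
\end{equation}
With $c_i=(q_i^{-1}-q_i)^{-1}$, there are real numbers $\eps_i$ such that
\begin{equation}\label{eq:rel}
X_iX_j^*-q^{-(\alpha_i,\alpha_j)}X_j^*X_i=\delta_{ij}\,c_i(1-\eps_iK_i^2).
\end{equation}
\end{prop}

\begin{proof}
Let $y\in\cA_\gamma$. We claim that
\begin{equation}\label{eq:local}
\langle\eta,(E_i\rhd y)\xi\rangle=0\qquad(\xi\in\ker y,\ \eta\in\ker y^*).
\end{equation}
Write $K_i\rhd y=\lambda y$. Consider the algebra of $2\times2$ matrices with diagonal entries in $\cA_0$, upper right entry in $\cA_\gamma$ and lower left entry in $\cA_{-\gamma}$. Applying $E_i$ to the first row and $\lambda E_i$ to the second defines an ordinary derivation $D$ from it to $M_2(B(H))$. For $x=\left(\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right)$, put
\[
Z_t=\int_0^1e^{istx}D(x)e^{i(1-s)tx}\,ds=\frac1{it}\sum_{n\ge1}\frac{(it)^n}{n!}D(x^n).
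\]
These operators are uniformly bounded. For $a\in\cA$ we have
\[
\vph\bigl(a^*(Z_t)_{12}\bigr)=\frac1{it}\,\vph\bigl((E_i^*\rhd a)^*(e^{itx})_{12}\bigr),
\]
so $(Z_t)_{12}\to0$ weakly as $t\to\infty$. On the other hand, $x$ kills $(\eta,0)$ and $(0,\xi)$, so $\langle\eta,(Z_t)_{12}\xi\rangle=\langle\eta,(E_i\rhd y)\xi\rangle$ for all $t$. This proves \eqref{eq:local}.

By \eqref{eq:local}, if $y$ vanishes on $H_\mu$ and $H_{\mu+\alpha_i}$, then $E_i\rhd y$ vanishes on $H_\mu$. So $E_i$, and by taking adjoints also $F_i$, is continuous on each $\cA_\gamma$. Hence the module algebra structure extends by continuity to $\cE$.

Let $p_\mu$ be the projection onto $H_\mu$, and define $X_ip_\mu=(E_i\rhd p_\mu)p_\mu$. For $y\in\cE_\gamma$, apply $E_i$ to both sides of $yp_\mu=p_{\mu+\gamma}yp_\mu$ and multiply by $p_\mu$ on the right. We get
\[
(E_i\rhd y)p_\mu+(K_i\rhd y)X_ip_\mu=X_iyp_\mu+p_{\mu+\gamma}\bigl(E_i\rhd(yp_\mu)\bigr)p_\mu ,
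\]
and the last term vanishes by degree. This gives the first formula in \eqref{eq:inner} on all of $\cE$, and the second follows by taking adjoints. If $X_i'$ is another solution, then $K_i^{-1}(X_i-X_i')$ commutes with $\cE$ and has nonzero weight, so it is zero.

Let $C_{ij}$ be the left hand side of \eqref{eq:rel}. For $x\in\cE$ of weight $\nu$, \eqref{eq:inner} gives
\[
[E_i,F_j]\rhd x=q^{-(\alpha_j,\nu)}C_{ij}x-q^{(\alpha_i,\nu)}xC_{ij}.
\]
Comparing with the relation in $U_q(\fr g)$, we see that $(C_{ij}-\delta_{ij}c_i)K_i^{-1}K_j^{-1}$ commutes with $\cE$, hence is a scalar. It is zero for $i\ne j$ by weight, and real for $i=j$.
\end{proof}

We have $\varrho X_i=q_i^{-2}X_i\varrho$. From now on we rescale each $K_i$ by a positive constant so that $\eps_i\in\{0,\pm1\}$. Applying the proposition to the direct sum of two irreducible $\Omega$-representations shows that they have the same $\eps$. So $\eps$ is an invariant of the class of $\Omega$, which we call its \emph{type}.

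If $V$ is a finite dimensional unitary representation, then $G_q$ acts on $B(V\ox H)$ as in Section \ref{sec:graphs}, with an invariant state of density proportional to $K_{2\rho}^{-1}\ox\varrho$. A direct check shows that the operators
\begin{equation}\label{eq:tensor}
K_i\ox K_i,\qquad E_i\ox1+K_i\ox X_i
\end{equation}
satisfy \eqref{eq:inner} and \eqref{eq:rel} for this action, with the same $\eps$.

\begin{rmk}
The $X_i$ also satisfy the quantum Serre relations. Indeed, the Serre elements are skew-primitive, so the uniqueness argument applies to them. Thus the $\Omega$-representations differentiate to representations of De Commer's $*$-Galois object that links the compact form of $U_q(\fr g)$ to the quantized enveloping algebra of a real Lie algebra $\fr g_\eps$ \cite{DC13,DCM20}. This is the sense in which $\Omega$ twists $G_q$ towards $\fr g_\eps$. If no $\eps_i$ is zero, $\fr g_\eps$ is the real form whose Vogan diagram is painted at the vertices with $\eps_i=-1$. Zeros of $\eps$ give contractions.
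\end{rmk}

\subsection{Finding the Obstruction}

\begin{thm}\label{thm:obstruction}
Let $\Omega$ be a cocycle on $G_q$ of type $\eps$.
\begin{enumerate}
\item If $\eps_i=1$ for all $i$, then $\Omega\sim1$.
\item If $\eps_i=-1$ and $\eps_j\ne0$, then $a_{ij}$ is even.
\end{enumerate}
In particular, if $G$ is simple, $\Omega\not\sim1$, and no $\eps_i$ is zero, then $G=\mathrm{Spin}(2n+1)$ and $\fr g_\eps=\fr{so}(2n,1)$ for some $n\ge1$.
\end{thm}

The idea for (2) is to restrict to the $i$-th copy of quantum $\SU(2)$, and to compute one expectation value there in two ways.

Note first that any nonzero graded subspace of $H^\circ$ stable under all $X_i,X_i^*$ contains a homogeneous vector killed by all $X_i$, namely one with the largest $\varrho$-eigenvalue. Such a vector generates an irreducible module, by positivity of the inner product. Hence $H^\circ$ is an orthogonal direct sum of graded irreducible highest weight modules.

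Let $G=\SU(2)$, put $z=K^{-1}$, and let $L$ be one of these summands. Write $z_+=z_+(L)$ for the value of $z$ on its highest weight vector, and put $z_-=\eps q^2/z_+$. Solving \eqref{eq:rel} recursively, we find on $L$
\begin{equation}\label{eq:f}
X^*X=f(z),\quad XX^*=f(q^2z),\qquad f(z)=C\,\frac{(z_+-z)(z-z_-)}{z^2},\quad C=\frac{q^3}{(1-q^2)^2}.
\end{equation}
If $\eps=1$, positivity forces $z_+=q^{-l}$ for an integer $l\ge0$, and $L\cong V_l$. If $\eps\le0$, then $L$ has an orthonormal basis $(v_n)_{n\ge0}$ with $zv_n=z_+q^{2n}v_n$, and is determined by $z_+$. In this case we put, for a polynomial $g$,
\[
I_\pm(g)=\frac{1-q^2}{z_+-z_-}\sum_{n\ge0}|z_\pm|\,q^{2n}g(z_\pm q^{2n}).
\]
We say that a regular element has \emph{spin at most $m$} if it lies in the sum of the isotypic components of $V_0,V_2,\dots,V_{2m}$.

\begin{lem}\label{lem:podles}
Let $\SU_q(2)$ act ergodically on $B(H)$ with $\eps\le0$, and let $L$ be as above.
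\begin{enumerate}
\item If $r$ is regular of weight zero and spin at most $m$, then its compression to $L$ is $g(z)$ for a polynomial $g$ of degree at most $m$, and $\vph(r)=I_+(g)+I_-(g)$.
\item On $L$ we have $\varrho\ge(1-q^2)z/(z_+-z_-)$.
\item If $\eps=0$, then $H^\circ=L$. If $\eps=-1$, then $z_+(L)z_+(L')\le q^2$ for every other summand $L'$.
\end{enumerate}
\end{lem}

\begin{proof}
By ergodicity all regular elements belong to $\cA$. Let $e$ be the projection onto $L$. It commutes with $X,X^*,K$, so $x\mapsto exe$ is a $U_q(\fr{sl}_2)$-linear map from $\cA$ to the locally finite part $\cB$ of $e\cE e$.

(1) Put $Z=Xz$ on $L$. From \eqref{eq:f} we get the relations of a Podle\'s sphere,
\begin{equation}\label{eq:sphere}
Zz=q^2zZ,\quad Z^*Z=C(z_+-z)(z-z_-),\quad ZZ^*=C(z_+-q^2z)(q^2z-z_-).
\end{equation}
We have $E\rhd z=(1-q^{-2})Z$ and $E\rhd Z=0$, and $F\rhd Z=q^{-2}zf(z)-q^2zf(q^2z)$ is affine in $z$. So the span of $1,z,Z,Z^*$ is a submodule. For $y\in e\cE e$ of weight $2k\ge0$, the equation $E\rhd y=0$ is a first order recursion for the matrix entries of $y$, so its solutions are the multiples of $Z^k$. Hence $\cB$ is generated by $z,Z,Z^*$ and contains each $V_{2k}$ once. By counting dimensions, its weight zero part of spin at most $m$ is spanned by $1,z,\dots,z^m$.

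Extend $I=I_++I_-$ to $\cB$ by zero on the nonzero weights. An element of weight $-2$ has the form $y=g(z)Z^*$, and
\[
E\rhd y=q^{-2}z^{-1}\bigl(\tilde g(q^2z)-\tilde g(z)\bigr),\qquad \tilde g(z)=z^2f(z)g(z).
\]
The sums in $I(E\rhd y)$ telescope to a multiple of $\tilde g(z_+)-\tilde g(z_-)=0$. Taking adjoints, $I$ also vanishes on $F\rhd\cB$. So $x\mapsto I(exe)$ is a unital invariant functional on $\cA$, and must equal $\vph$.

(2) We first show that $I_-(y^*y)\ge0$ for homogeneous $y\in\cB$. We may assume $z_-<0$. The polynomial $y^*y$ is computed using \eqref{eq:sphere} alone. These relations are symmetric in $z_\pm$, and have a second $*$-representation in which $z$ has eigenvalues $z_-q^{2n}$ and $Z$ is a weighted shift. So the polynomial is nonnegative at these points.

Now let $x\in\cA_0$, and let $e'$ project onto any summand $L'$. Then $z_+(L')=q^kz_+$ for some $k\in\Z$. By counting dimensions of weight spaces, $V_1\ox L$ with the operators \eqref{eq:tensor} has highest weight vectors with $z=q^{\pm1}z_+$. So there is an isometric module map $\iota\colon L'\to V\ox L$, with $V=V_1^{\ox|k|}$. The operator $\iota e'xe$ is a locally finite vector of the tensor product module $V\ox e\cE e$, hence lies in $V\ox\cB$. Expanding in a weight basis of $V$, we see that $ex^*e'xe$ is a finite sum of elements $y^*y$ as above.

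The sum of $ex^*e'xe$ over all $L'$ converges to $ex^*xe$ on each $v_n$. Its terms are polynomials of bounded degree, so it converges in a finite dimensional space. Therefore $I_-(ex^*xe)\ge0$, and (1) gives
\[
\vph(x^*x)\ge I_+(ex^*xe)\ge\frac{(1-q^2)z_+}{z_+-z_-}\,\|xv_0\|^2 .
\]
Letting $x$ tend in $2$-norm to the projection onto $\C v_0$, we obtain (2) on $v_0$. This suffices, because $\varrho$ is proportional to $z$ on $L$.

(3) By (2), $\vph(e)\ge z_+^2/(z_+^2-\eps q^2)$. These lower bounds for different summands have sum at most $1$, which gives the claim.
\end{proof}

We return to an action $\beta$ of a general $G_q$ on $B(H)$. Let $\beta_i$ be its restriction to the subgroup $\SU_{q_i}(2)$ attached to $\alpha_i$, and let $M$ be the algebra of $\beta_i$-invariant elements of degree zero.

\begin{lem}\label{lem:corner}
The algebra $M$ is a product of matrix algebras. If $p\in M$ is a minimal projection, then $\beta_i$ is ergodic on $B(pH)$, and its operator from Proposition \ref{prop:X} is $pX_i$. Moreover, for $j\ne i$ the operator $Y=pX_jp$ satisfies
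\begin{equation}\label{eq:Y}
YY^*-q_j^{-2}Y^*Y=c_j(r-\eps_jK_j^2)\quad\text{on }pH^\circ,
\end{equation}
where $r\in B(pH)$ is $\beta_i$-regular, of degree zero and of spin at most $m=-a_{ij}$.
\end{lem}

\begin{proof}
The fixed point algebra of $\beta_i$ is the range of a normal conditional expectation on $B(H)$, hence a product of type I factors. The connected groups $T$ and $\sigma^\vph$ preserve each factor. On it they are implemented by a unitary representation and by a density matrix commuting with it, whose joint eigenspaces are finite dimensional. So $M$ is a product of matrix algebras, and its minimal projections are minimal in the fixed point algebra of $\beta_i$.

The $G_q$-isotypic components of an element of $M$ belong to $M\cap\cA$. Hence $M\cap\cA$ is dense in $M$ in $2$-norm, and it maps onto every finite sum of blocks of $M$. By \eqref{eq:inner} and density, $p$ commutes with $X_i$. So $pX_i$ implements $E_i$ on $p\cA p$, and the uniqueness argument of Proposition \ref{prop:X} identifies it with the operator for $B(pH)$.

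Let $p'\le1-p$ be a projection in a finite sum of blocks of $M$. Choose $y\in M\cap\cA$ that agrees with $p$ on the blocks meeting $p+p'$. Then $E_j\rhd y=X_jy-yX_j$, so
\[
p'X_jp=p'(E_j\rhd y)p,\qquad pX_jp'=-p(E_j\rhd y)p' .
\]
The element $E_j\rhd y$ has weight $-m$ for $\beta_i$, and is killed by $F_i$ because $[E_j,F_i]=0$. So it lies in the $V_m$-isotypic component for $\beta_i$. Therefore $pX_j^*p'X_jp$ and $pX_jp'X_j^*p$ are $\beta_i$-regular elements of $B(pH)$, of degree zero and spin at most $m$. By ergodicity such elements form a finite dimensional, hence closed, subspace of $\cE_0$. Letting $p'$ increase to $1-p$, we see that $pX_j^*(1-p)X_jp$ and $pX_j(1-p)X_j^*p$ belong to it. Compressing \eqref{eq:rel} for the pair $(j,j)$ by $p$ now gives \eqref{eq:Y}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Take an irreducible $\Omega$-representation on $H$.

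(1) The operators $K_i$, $X_i$ and $X_i^*K_i^{-1}$ satisfy the relations of $U_q(\fr g)$. By \eqref{eq:f}, the highest weights of the irreducible summands of $H^\circ$ are dominant integral. So these summands are finite dimensional, and integrate to a unitary representation $W$ of $G_q$ on $H$. By \eqref{eq:inner}, for $x\in\cA$ the elements $\beta(x)$ and $W(x\ox1)W^*$ have the same block between any two summands. By density, $W$ implements $\beta$, and so $\Omega\sim1$.

(2) We may assume $j\ne i$ and $m=-a_{ij}\ge1$. Put $z=K_i^{-1}$. Replacing $H$ by $V\ox H$ as in \eqref{eq:tensor}, we can make $z$ have an eigenvalue as large as we like. So we can find a minimal projection $p\in M$, and a summand $L$ of $pH^\circ$ for the action $\beta_i$, such that
\[
z_+q_i^{3m}>q_i^2/z_+ .
\]
We apply Lemma \ref{lem:podles} to $B(pH)$, with $q_i$ in place of $q$, and write $\vph_p=\Tr(\varrho_p\,\cdot\,)$ for its invariant state. Here $\varrho_p$ is a multiple of $p\varrho$. By part (3) of that lemma, $z\le q_i^2/z_+$ on the orthogonal complement of $L$ in $pH^\circ$. In particular $z$ is bounded on $pH$, and $v_0$ spans an eigenspace of $z$ there. So $v_0$ has a $T$-weight $\lambda$, and $v_n$ has weight $\lambda-n\alpha_i$. It follows that $K_j^2=\kappa z^m$ on $L$, for some $\kappa>0$.

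Take $Y$ and $r$ from Lemma \ref{lem:corner}. For $0\le n\le m$, the vectors $Yv_n$ and $Y^*v_n$ lie in the eigenspaces of $z$ for $z_+q_i^{2n\pm m}>q_i^2/z_+$, hence in $L$. Their $T$-weights $\lambda-n\alpha_i\pm\alpha_j$ do not occur in $L$, so they are zero. By \eqref{eq:Y}, the compression of $r$ to $L$ agrees with $\eps_j\kappa z^m$ on $v_0,\dots,v_m$. Both are polynomials in $z$ of degree at most $m$, so they are equal. Lemma \ref{lem:podles}(1) gives
\begin{equation}\label{eq:first}
\eps_j\vph_p(r)=\kappa\bigl(I_+(z^m)+I_-(z^m)\bigr).
\end{equation}

For the second computation, consider a string $\bigoplus_{n\in\Z}pH_{\mu+n\alpha_j}$. When $n$ increases by one, the eigenvalue of $\varrho_p$ is multiplied by $q_j^{-2}>1$, and that of $z$ by $q_i^m<1$. Both operators are bounded on $pH$, so the string is finite dimensional. It is stable under $Y$ and $Y^*$. Since $\varrho_pY=q_j^{-2}Y\varrho_p$, the trace of $\varrho_p(YY^*-q_j^{-2}Y^*Y)$ over it is zero. Summing over all strings, and using \eqref{eq:Y} and Lemma \ref{lem:podles}(2), we obtain
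\begin{equation}\label{eq:second}
\eps_j\vph_p(r)=\sum_\mu\Tr_{pH_\mu}(\varrho_pK_j^2)\ge\kappa\sum_{n\ge0}\langle v_n,\varrho_pz^mv_n\rangle\ge\kappa I_+(z^m).
\end{equation}
From \eqref{eq:first} and \eqref{eq:second} we get $I_-(z^m)\ge0$. As $z_-<0$, this means that $m$ is even.

Finally, under the last hypotheses of the theorem some $\eps_i$ equals $-1$ by (1), and for each such $i$ all $a_{ij}$ are even by (2). In a connected Dynkin diagram this happens only for the short simple root of $B_n$, where $B_1=A_1$. Painting this vertex gives $\fr{so}(2n,1)$.
\end{proof}

\subsection{Example: Real Forms of Hermitian Type}

For $G=\SU(p+1)$ with $p\ge2$, every vertex has a neighbor with $a_{ij}=-1$. So no cocycle on $\SU_q(p+1)$ has type $\fr{su}(p,1)$, whichever Vogan diagram is used. More generally, $\fr{so}(2n,1)$ is of Hermitian type only for $n=1$. Hence, among the formal twists of \cite{EY22} from $\fr k\oplus i\fr p$ to $\fr k\oplus\fr p$, the only one with a unitary counterpart is the one for $\fr{su}(1,1)$, realized in \cite{DC11c}. There is no such obstruction for $\fr p\rtimes\fr k$. Its $\eps$ takes only the values $0$ and $1$, and these types correspond to the quantum flag manifolds \cite{DCM20}.

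For $\fr{su}(1,1)$ itself, the counterpart is far from unique when $q$ is small. Indeed, a cocycle on $\SU_q(2)$ of type $1$ is trivial. For type $0$, Lemma \ref{lem:podles}(3) shows that each irreducible $\Omega$-representation consists of a single module $L$. Since $V_1\ox L$ is a sum of two such modules, every vertex has valence two, and the graph is $A_{\infty,\infty}$. So all remaining classes in Theorem \ref{thm:class} have type $\fr{su}(1,1)$. For $q^{-2}>\lambda_1$, the quantum group of Koelink and Kustermans is thus one among continuum many non-isomorphic twists of the same infinitesimal type.

\begin{rmk}
Theorem \ref{thm:obstruction} restricts the type of a cocycle, and is not a full computation of $H^2(G_q)$ in higher rank. In particular, we do not treat the existence or uniqueness of cocycles of type $\fr{so}(2n,1)$ for $n\ge2$.
\end{rmk}

\end{document}
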